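\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}

\begin{document}

\begin{center}
{\bf\Large A De Bruijn--Erd\H os theorem\\ for all large graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\vspace{-0.3cm}
{\small The Chen--Chv\'atal conjecture says that a metric space on $n$
points has at least $n$ lines unless one line contains all the points.
We prove that every connected bridgeless graph on $n$ vertices has
$\Omega(n^{8/7}/(\log n)^{2/7})$ lines. This establishes the conjecture
for all sufficiently large connected graphs. The exponent is best
possible: we construct graphs with only $O(n^{8/7})$ lines, none of which
contains all the vertices. They disprove a conjectured lower bound of
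order $n^{4/3}$.}

\section{Introduction}

If $n$ points in the plane are not all collinear, then at least $n$
lines pass through two or more of them \cite{E43,DE48}. This statement
can be put to any metric space. With $d$ standing for the metric, write
$[abc]$ when $d(a,b)+d(b,c)=d(a,c)$, and define the {\em line\/}
generated by distinct points $a$ and $c$ as
\[
\ov{ac}=\{p: [pac]\vee[apc]\vee[acp]\}.
\]
A line is {\em universal\/} if it contains every point. The following
question of Chen and Chv\'atal \cite{CC08} is now known as their
conjecture.
\begin{itemize}
\item[(i)] {\em Does every metric space on $n\ge2$ points with no
universal line have at least $n$ lines?}
\end{itemize}

The question has remained open even for connected graphs with their
shortest-path metric. Beaudou, Bondy, Chen, Chiniforooshan, Chudnovsky,
Chv\'atal, Fraiman and Zwols \cite{chordal} answered it affirmatively for
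chordal graphs. The same answer is known for several other classes,
among them distance-hereditary graphs \cite{AK}, a common
generalization of these two classes \cite{AMRZ}, graphs with no induced
house or hole \cite{ABMZ}, locally connected graphs \cite{MPZ}, and
graphs of diameter two \cite{C14} or three \cite{MV}. For arbitrary
connected graphs with no universal line, the lower bound on the number
of lines was raised from $\Omega(n^{2/7})$ \cite{CC11} to
$\Omega(n^{4/7})$ by Aboulker, Chen, Huzhang, Kapadia and Supko
\cite{ACHKS}. The best bound that we know of is due to Huang \cite{H}:
\begin{itemize}
\item every metric space on $n$ points with no universal line has
$\Omega(n^{2/3})$ lines.
\end{itemize}

Much more is known when distances are small. Chiniforooshan and
Chv\'atal \cite{CC11} showed that
\begin{itemize}
\item[(ii)] {\em every metric space on $n$ points whose nonzero
distances belong to $\{1,2\}$ has $\Omega(n^{4/3})$ lines.}
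\end{itemize}
The same bound holds for graphs of bounded diameter \cite{ACHKS}, and it
has been conjectured for all connected graphs with no universal line
(see \cite{ACHKS} and \cite[Conjecture 3]{C18}). We will show that the
right exponent is $8/7$.

\begin{theorem}\label{main}
Every connected bridgeless graph on $n\ge3$ vertices has
\[
\Omega\bigl(n^{8/7}/(\log n)^{2/7}\bigr)
\]
distinct lines.
\end{theorem}

\begin{theorem}\label{upper}
For every $n\ge3$ there is a connected graph on $n$ vertices with no
universal line and $O(n^{8/7})$ distinct lines.
\end{theorem}

The two ends of a bridge generate a universal line. Hence
Theorem~\ref{main} applies to every connected graph with no universal
line, and the answer to (i) is `yes' for all but finitely many connected
graphs. We do not settle (i) for the remaining small graphs, nor for
general metric spaces.

Several ideas below have earlier sources. Lemma~\ref{cut} is modelled on
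the cut vertex lemma of \cite{chordal}. The order defined by a root
vertex, observation~(\ref{star}), and the classification of pairs
generating the same line (Lemma~\ref{two}) come from \cite{ACHKS}; see
also \cite{H}. Lemma~\ref{joints} is a version for graphs of Huang's
collinear orderings \cite{H}. Lemma~\ref{band} uses the heavy and light
edges of Sleator and Tarjan \cite{ST}. Gluing many copies of one graph
at a vertex, as we do for Theorem~\ref{upper}, follows an example of
Chen reported in \cite{C18}.

\section{The proof}

Throughout this section, $G$ is a connected graph with $t$ lines, and
all implied constants are absolute. The plan is as follows. Suppose that
most vertices have degree two and that they form $B$ paths. Pairs within
these paths give about $n^2/B$ lines. On the other hand, $G$ has about
$B^{4/3}$ lines, up to a logarithmic factor. The two bounds meet at
$n^{8/7}$.

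A {\em geodesic\/} is a shortest path. We write $[p_1\dots p_k]$ if
$d(p_1,p_k)=\sum_i d(p_i,p_{i+1})$, with repeated vertices allowed. Such
a relation survives the deletion of terms, and also the insertion of $z$
between consecutive terms $p,q$ with $[pzq]$. Put
\[
I(a,c)=\{p:[apc]\},\quad I^\circ(a,c)=I(a,c)\sm\{a,c\},\quad
S(a,c)=\{p:[pac]\},
\]
so that $\ov{ac}$ is the disjoint union of $S(a,c)$, $I^\circ(a,c)$ and
$S(c,a)$. In this section, a {\em pair\/} consists of two distinct
{\em nonadjacent\/} vertices. An {\em end\/} of a line is a vertex of a
pair that generates it. Observe that
\begin{equation}\label{star}
\mbox{if $p,q,z\ne a$ and $[paq]$, $[qaz]$, $[zap]$, then
$z\notin\ov{pq}$.}
\end{equation}

\subsection*{Pairs that generate the same line}

\begin{lemma}\label{cut}
Let a pair $ac$ generate $L$.
\begin{itemize}
\item[\rm(a)] Every $p\in L$ is joined to $a$ by a geodesic in $L$. If
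$p\in S(a,c)\cup I(a,c)$, then all geodesics from $p$ to $a$ lie in $L$.
\item[\rm(b)] No vertex of $S(a,c)\sm\{a\}$ has a neighbour in
$L\sm S(a,c)$, and $L\sm S(a,c)$ is the component of $G[L]-a$ that
contains $c$.
\item[\rm(c)] If $e$ is an end of $L$, if $p\in L$, and if exactly one
of $e,p$ belongs to $S(a,c)$, then $[eap]$.
\end{itemize}
\end{lemma}
\begin{proof}
Geodesics to $a$ that start in $S(a,c)$ or in $I(a,c)$ stay in that set,
and from $S(c,a)$ there is a geodesic to $a$ through $c$. This proves
(a).

Let $\ell=d(a,c)\ge2$ and $p\in S(a,c)\sm\{a\}$. As $d(p,c)>\ell$,
vertex $p$ has no neighbour in $I(a,c)\sm\{a\}$. The function
$d(\cdot,c)-d(\cdot,a)$ changes by at most $2$ along an edge, equals
$\ell$ at $p$, and equals $-\ell$ on $S(c,a)$. So $p$ has no neighbour
in $S(c,a)$ either. Geodesics to $c$ from $L\sm S(a,c)$ stay in this
set, and (b) follows.

By (a), some geodesic from $e$ to $p$ lies in $L$; by (b), it passes
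through $a$. This proves (c).
\end{proof}

Two pairs generating the same line are {\em apart\/} if they can be
written as $ac$ and $a'c'$ with $[caa'c']$. We then call $a$ and $a'$,
which may coincide, their {\em inner ends}. They {\em overlap\/} if they
span subpaths of one geodesic and these subpaths share an edge. The two
possibilities exclude each other. A pair $ac$ is {\em closed\/} if
$\ov{ac}=I(a,c)$, and {\em open\/} otherwise.

\begin{lemma}\label{two}
Let pairs $ac$ and $a'c'$ generate the same line.
\begin{itemize}
\item[\rm(a)] If $a',c'\in S(a,c)$, then the pairs are apart and $a$ is
an inner end.
\item[\rm(b)] If $[caa'c']$, then $[pcaa'c']$ for all $p\in S(c,a)$.
\item[\rm(c)] If $ac$ is open, then the pairs are apart or overlap.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{cut}(b), geodesics from $a'$ to $c'$ cannot leave
$S(a,c)$. So $c\notin I(a',c')$, and we may assume $[ca'c']$. Together
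with $[caa']$, this gives $[caa'c']$.

(b) The set $S(c,a)$ induces a connected graph, avoids $a'$, and
contains the vertex $c$ of $S(a',c')$. Hence $[pa'c']$ by
Lemma~\ref{cut}(b). Lemma~\ref{cut}(c) gives $[paa']$, and the claim
follows.

(c) Suppose that the pairs are not apart. If $a'\in S(a,c)$, then
$c'\notin S(a,c)$ by (a). So $[a'ac'c]$ with $c'\ne a$, or else
$[a'acc']$ by Lemma~\ref{cut}(c); in both cases the pairs overlap. By
symmetry, it remains to exclude the case where $a',c'\in I^\circ(a,c)$
and $a,c\in I^\circ(a',c')$. As $ac$ is open, we may assume that there
is a vertex $p\in S(a,c)\sm\{a\}$. Then $[paa']$, $[pac']$ and
$[a'ac']$, so $p\notin\ov{a'c'}$ by (\ref{star}), a contradiction.
\end{proof}

An {\em ear\/} is a component of the subgraph induced by the vertices of
degree two. Let $Z$ be a shortest cycle through an edge $ab$, and let
$q$ be reached from $a$ in $\lfloor|Z|/2\rfloor$ steps along $Z$,
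starting away from $b$. Since $Z-ab$ is a geodesic of $G-ab$,
\begin{equation}\label{cycle}
d(q,a)=\lfloor|Z|/2\rfloor\quad\mbox{and}\quad
d(q,b)=\lceil|Z|/2\rceil-1.
\end{equation}

\begin{lemma}\label{ears}
If $G$ is bridgeless and its ears have $k_1,\dots,k_B$ vertices, then
$\sum k_i^2=O(t+B)$.
\end{lemma}
\begin{proof}
In each ear with $k\ge2$ vertices, choose a path $R$ with
$\lfloor k/2\rfloor$ vertices. A cycle that meets an ear contains all of
it, so every subpath of $R$ is the only geodesic between its ends. It
suffices to show that the pairs $ac$ of interior vertices of a common
path $R$, taken over all ears, generate distinct lines.

Let $b$ be the neighbour of $a$ outside $I(a,c)$. By (\ref{cycle}),
there is a vertex $q\in S(c,a)$ for which $[qab]$ fails. If $\ov{ac}$
had an end $e\in S(a,c)\sm\{a\}$, we would have $[abe]$ and, by
Lemma~\ref{cut}(c), $[qae]$; these give $[qab]$. By symmetry, all ends
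of $\ov{ac}$ lie in $I(a,c)$. So two of our pairs with the same line
span the same subpath, and are equal.
\end{proof}

\begin{lemma}\label{closed}
Every line is generated by $O(\sqrt t)$ closed pairs.
\end{lemma}
\begin{proof}
Let $L$ be generated by $N$ closed pairs; we will show
$\binom N2\le t$. The two vertices of each of them are at distance
$\ell$, the largest distance within $L$. A vertex $a$ of such a pair
determines its partner $a^*$, and $d(p,a)+d(p,a^*)=\ell$ for all
$p\in L$. If $\ell=2$, vertices from different pairs are adjacent. The
line $\ov{ab}$ then contains $a,a^*,b,b^*$ and no other vertex of the
$N$ pairs, and we are done.

If $\ell\ge3$, then from every two of the pairs we can select
nonadjacent vertices $a$ and $b$, one from each. We have
$b^*\in S(a,b)$ and $a^*\in S(b,a)$, so $ab$ is open. Suppose that two
selections $ab$ and $a'b'$ generate the same line. If they are apart,
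say $[baa'b']$, then Lemma~\ref{two}(b) gives $d(a^*,b')>\ell$, which is
impossible. So they overlap, and we may assume $a'\in I^\circ(a,b)$. The
distances from $a'^*$ to $a$ and $b$ are $\ell-d(a',a)$ and
$\ell-d(a',b)$. Their difference is less than $d(a,b)$ in absolute
value, and their sum is greater than $d(a,b)$. Thus
$a'^*\notin\ov{ab}$, although $a'^*\in\ov{a'b'}$, a contradiction.
\end{proof}

\subsection*{Columns}

Fix a vertex $r$, the {\em root}. Call $h(p)=d(r,p)$ the {\em height\/}
of $p$, and write $p\le q$ if $[rpq]$. This is a partial order, and
$d(p,q)\ge|h(p)-h(q)|$ with equality just for comparable $p,q$. The
lower neighbours of a vertex are its {\em parents\/} and the higher ones
its {\em children}. Let $T(p)$ be the set of vertices comparable with
$p$. A {\em column\/} is a maximal set of vertices with the same $T(p)$;
every column is a chain. By Lemma~\ref{cut}(b),
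\begin{itemize}
\item[(C1)] if pairs $ry$ and $ry'$ generate the same line $L$, and
$y,y'$ lie in one component of $G[L]-r$, then $y,y'$ lie in one column.
\end{itemize}
Indeed, both $T(y)$ and $T(y')$ consist of that component and $r$.

Let $u<v$ belong to a column $P$, and put $T=T(u)$. Every vertex
comparable with a vertex of $I(u,v)$ belongs to $T$. It follows that a
vertex which is the only one of its height in $I(u,v)$ belongs to $P$.
If $u$ and $v$ are consecutive in $P$ and nonadjacent, we call $I(u,v)$
a {\em bead\/} of $P$, with {\em bottom\/} $u$ and {\em top\/} $v$. A
bead has at least two vertices of each intermediate height. Going up to
the top and down again shows that
\begin{itemize}
\item[(C2)] if $y$ is an interior vertex of a bead, then each child of
$y$ is joined to the bottom by a path in the bead that avoids $y$.
\end{itemize}
For $z$ in $P$ or in a bead of $P$, a {\em rung\/} at $z$ is a neighbour
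$w$ of $z$ outside $T$. Such a $w$ has the same height as $z$, and
$d(w,q)=d(z,q)+1$ for all $q\in P$. Consequently, for $u<v$ in $P$,
\begin{itemize}
\item[(C3)] a rung at $z$ belongs to $\ov{uv}$ if and only if
$z\notin I^\circ(u,v)$; and if $z\in I^\circ(u,v)$, then every neighbour
of $z$ outside $I(u,v)$ is a rung.
\end{itemize}
The last fact concerns arbitrary comparable pairs:
\begin{itemize}
\item[(C4)] if pairs $u<v$ and $u'<v'$ generate the same line, then $u$
and $u'$ are comparable or $[vuu'v']$.
\end{itemize}
To see this, note that $r\in S(u,v)\cap S(u',v')$. If $u$ and $u'$ are
incomparable, Lemma~\ref{cut}(c) with $p=r$ forces $u'\in S(u,v)$ and
$u\in S(u',v')$. Then $v'\in S(u,v)$, since otherwise $[u'uv']$. Now
Lemma~\ref{two}(a) applies, and the inner ends must be $u$ and $u'$.

\begin{lemma}\label{beads}
If $\beta(P)$ is the number of beads of column $P$, then
$\sum_P\binom{\beta(P)}2\le t$.
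\end{lemma}
\begin{proof}
In each bead choose two parents $b,b^*$ of the top. The top is the only
child of $b$, so $b$ determines the bead. Two beads of one column give a
pair $b<c$, and neither $b^*$ nor $c^*$ belongs to $\ov{bc}$. Suppose
that a pair $b'<c'$ of this kind generates the same line.

If $b<b'$, then $b^*\in I(r,b')\subseteq\ov{b'c'}$, which is impossible;
likewise $b'<b$ is impossible. If $[cbb'c']$, then the top $z$ of the
bead of $c$ satisfies $[zbb'c']$ by Lemma~\ref{two}(b). As $[zc^*b]$, we
get $c^*\in\ov{b'c'}$, again impossible. So $b=b'$ by (C4). Finally,
$c<c'$ would put $c^*$ in $I(b,c')$, and $c'<c$ is symmetric. Hence
$c=c'$.
\end{proof}

A {\em $k$-ladder\/} is a sequence $u_1<\dots<u_k<m<v_1<\dots<v_k$ of
vertices of one column, with a rung at each of them. Two ladders are
{\em separate\/} if they lie in different columns or one lies entirely
below the other.

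\begin{lemma}\label{ladders}
If there are $k^2$ pairwise separate $k$-ladders, then $k^4\le4t$.
\end{lemma}
\begin{proof}
Call the $k^2$ pairs $u_iv_j$ of a ladder its {\em spans}. By (C3),
spans of one ladder generate distinct lines. A {\em match\/} consists of
two distinct spans that generate the same line. There are $k^4$ spans,
hence at least $k^4-t$ matches. It suffices to show that there are at
most $\binom{k^2}2+t$ matches.

\medskip
{\em Step 1: if spans $u<v$ and $u'<v'$ match, then $[vuu'v']$.}

Otherwise we may assume $u\le u'$ by (C4). Let $L$ be the common line
and $m$ the middle vertex of the ladder of $uv$. Then $u'$ is comparable
with $m$.

Suppose $m\le u'$, and let $w$ be a rung at $m$, so that $w\notin L$. If
$w$ is comparable with $u'$, then $w\in I(r,u')$. If not, then $w$ is
not comparable with $v'$ either, so $d(w,u')=d(m,u')+1$ and
$d(w,v')=d(m,v')+1$. In both cases $w\in S(u',v')\subseteq L$, a
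contradiction.

So $u\le u'<m$. As the ladders are separate, $u'$ is an interior vertex
of a bead contained in $I(u,v)$. By (C2), a child of $u'$ in $I(u',v')$
is joined to $r$ by a path in $L$ that avoids $u'$. This contradicts
Lemma~\ref{cut}(b) and completes Step~1.

\medskip
Every match therefore has the following two properties, as well as their
mirror images:
\begin{align}
&[pvuu'v']&&\mbox{for all $p\in S(v,u)$},\label{m1}\\
&d(w,v')\le d(z,v')&&\mbox{for every rung $w$ at a vertex
$z\in I^\circ(u,v)$}.\label{m2}
\end{align}
The first is Lemma~\ref{two}(b). If the second failed, we would have
$[wzu'v']$ and so $w\in\ov{u'v'}$, contrary to (C3).

\medskip
{\em Step 2: all matches between two given ladders have the same upper
vertices $v$ and $v'$.}

Suppose that $uv$ matches $u'v'$ and $xy$ matches $x'y'$, with $v<y$ in
the first ladder. Let $w$ be a rung at $v$. Applying (\ref{m2}) to the
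second match gives
\begin{equation}\label{short}
d(w,y')\le d(v,y').
\end{equation}
By (\ref{m1}) we have $[wvuu'v']$, so (\ref{short}) forces $y'>v'$. Then
$[vv'y']$ by (\ref{m1}), and (\ref{short}) shows that a geodesic from
$w$ to $y'$ avoids $v'$. Let $p$ be its last vertex outside $I(v',y')$,
and $z$ the next vertex. Either $p$ is a rung at $z$, or $z=y'$ and $p$
is a child of $z$. In both cases $[pzv'u']$, so $[pzv]$ by (\ref{m1}).
Hence $d(w,p)\ge d(v,p)-1=d(v,z)$, and
\[
d(w,y')\ge d(v,z)+1+d(z,y')>d(v,y').
\]
This contradicts (\ref{short}) and completes Step~2.

\medskip
For fixed $v$, the line $\ov{uv}$ grows strictly as $u$ moves up the
lower part of the ladder. So the matches between two given ladders can
be listed in such a way that both $u$ and $u'$ increase. For each match
except the first in its list, call $uu'$ a {\em base}. The next step
shows that there are at most $t$ bases, which finishes the proof.

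\medskip
{\em Step 3: distinct bases generate distinct lines.}

Let $uu'$ be a base, let $u_0<u$ and $u_0'<u'$ come from the preceding
match, and put $M=\ov{uu'}$. By Step~1,
\[
[v\,u\,u_0\,u_0'\,u'\,v'].
\]
Thus $d(u,u')\ge|h(u)-h(u')|+2$, so $u$ and $u'$ are incomparable and
nonadjacent. Also $v\in S(u,u')$ and $v'\in S(u',u)$, so $uu'$ is open.

We first find a vertex $q\in S(u',u)$ for which $[quv]$ fails. A
geodesic from a rung at $v'$ down to $r$ starts in $S(v',u')$, ends
outside this set, and avoids $v'$. Let $pq$ be its first edge leaving
$S(v',u')$. By Lemma~\ref{cut}(b), $q\notin\ov{u'v'}=\ov{uv}$. In
particular $[quv]$ fails and $d(q,u')\le d(p,u')$. By (\ref{m1}) we have
$[pu'uv]$, so all geodesics from $p$ to $u$ lie in $\ov{uv}$. Therefore
\[
d(q,u)\ge d(p,u)=d(p,u')+d(u',u)\ge d(q,u')+d(u',u),
\]
which means $q\in S(u',u)$.

Next, every end $e$ of $M$ in $S(u,u')\sm\{u\}$ belongs to
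$I^\circ(u,v)$. Indeed, Lemma~\ref{cut}(c) gives $[v'ue]$, so the
distance from $v'$ increases along a geodesic from $u$ to $e$. By
(\ref{m2}) for the preceding match, this geodesic cannot step from
$I^\circ(u_0,v)$ to a rung. On $I(u_0,v)$, the distance from $v'$ is the
height plus a constant. So the geodesic climbs until it ends or reaches
$v$. It cannot reach $v$, because $[que]$ by Lemma~\ref{cut}(c), while
$[quv]$ fails.

Now let another base $yy'$ generate $M$, and suppose that
$y\in S(u,u')\sm\{u\}$, so that $y\in I^\circ(u,v)$. We claim that
$y'\notin S(u,u')$ and that $y$ belongs to the ladder of $u$. If
$y'\in S(u,u')$, then $y'\in I(u,v)$, and Lemma~\ref{two}(a) gives
$[uyy']$ or $[uy'y]$. This makes $y$ and $y'$ comparable, which they are
not. So $y'\notin S(u,u')$, and $[yuy']$. Some child of $y$ lies in
$S(y,y')$. If $y$ were an interior vertex of a bead of the column of
$u$, then (C2) would join this child to $u$ by a path in $M$ avoiding
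$y$, contrary to Lemma~\ref{cut}(b). Hence $y$ is in the column of $u$.
As the ladders are separate, the claim follows.

By the claim and its symmetric versions, the two bases are not apart.
So they overlap; name them so that $u,y$ precede $u',y'$ on a common
geodesic. The claim then puts $u,y$ in one ladder and $u',y'$ in one
ladder. The two matches are thus in the same list, and we may assume
$u<y$ and $u'<y'$. Then $[yuu'y']$.

Let $w$ be a rung at $y$. By (C3), $w$ belongs to $\ov{yv}=\ov{y'v'}$
but not to $\ov{uv}=\ov{u'v'}$. Since $y\in S(y',v')\sm\{y'\}$,
Lemma~\ref{cut}(b) gives $[wy'v']$. Therefore $[wu'y']$ must fail. But
if $w\in M$, then $w\in S(u,u')$ by Lemma~\ref{cut}(b), and $[wu'y']$ by
Lemma~\ref{cut}(c). If $w\notin M$, then $d(w,y')=d(y,y')$ because
$M=\ov{yy'}$, and $d(w,u')\le d(y,u')$ because $M=\ov{uu'}$; these give
$[wu'y']$ as well. This contradiction completes Step~3.
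\end{proof}

Call a set $X$ of vertices {\em scattered\/} if every geodesic through
three vertices of $X$ has a vertex of degree at least three strictly
between the outer two. Fix a scattered set $X$. Let $k$ be the least
positive integer with $k^4>4t$, and put
\[
\rho=6(2k+1)=O(t^{1/4}).
\]
A column is {\em long\/} if it contains at least $\rho$ vertices of $X$.

\begin{lemma}\label{long}
For every root, $O(t^{3/4})$ vertices of $X$ lie in long columns.
\end{lemma}
\begin{proof}
Let a column $P$ contain $\xi\ge\rho$ vertices of $X$. Between the first
and last of any three of them there is a bead, or else a vertex of $P$
with a rung. So $P$ has at least $\lfloor(\xi-1)/2\rfloor\ge\xi/3$ beads
and vertices with rungs in total.

If $\beta(P)\ge\xi/6$, then $\binom{\beta(P)}2\ge k\xi/6$. By
Lemma~\ref{beads}, such columns contain at most $6t/k$ vertices of $X$.
Otherwise at least $\xi/6$ vertices of $P$ have rungs, and $P$ contains
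at least $\xi/(2\rho)$ separate $k$-ladders. By Lemma~\ref{ladders},
such columns contain at most $2\rho k^2$ vertices of $X$.
\end{proof}

\subsection*{Overlapping pairs}

\begin{lemma}\label{joints}
Let $F$ be a nonempty set of pairwise overlapping pairs that generate
$L$. Then $L$ contains a geodesic $\Pi$ through all the vertices of
these pairs, with the following properties. Call a vertex a {\em
joint\/} if it lies on every geodesic in $L$ between the two extremities
of $\Pi$. Then all vertices of pairs in $F$ are joints, and every vertex
of $L$ lies on a geodesic through all the joints.
\end{lemma}
\begin{proof}
Among the vertices of pairs in $F$, choose $e$ and $f$ at the largest
distance, with $ee'$ and $f'f$ in $F$. As these two pairs overlap, $f'$
precedes $e'$ on a geodesic $\Pi$ from $e$ to $f$, and $\Pi$ lies in
$I(e,e')\cup I(f',f)\subseteq L$.

Let $xy\in F$. If $e\in I^\circ(x,y)$, then one of $x,y$ lies in
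$S(e,e')\sm\{e\}$, and by Lemma~\ref{cut}(c) it is farther from $f$ than
$e$ is. So $e$, and likewise $f$, lies in $S(x,y)$ or $S(y,x)$. If they
lay in the same one of these sets, then so would $\Pi$, and $ee'$ and
$xy$ would be apart by Lemma~\ref{two}(a). Hence every path in $L$ from
$e$ to $f$ passes through $x$ and $y$.

The set $S(e',e)$ induces a connected graph, avoids $f'$, and contains
$e'\notin S(f',f)$. So it is disjoint from $S(f',f)$. By symmetry, we
need only consider vertices $p\in I(e,e')\cup S(e,e')$. If
$p\in I(e,e')$, then $p$ lies on a geodesic in $L$ from $e$ to $f$. If
$p\in S(e,e')$, then $[pef]$ by Lemma~\ref{cut}(c).
\end{proof}

Fix a vertex $o$, and call two vertices $x,y$ {\em wide\/} if
$d(x,y)\ge d(o,x)$ and $d(x,y)\ge d(o,y)$. If $xy$ is wide and $[xyz]$,
then $xz$ is wide. Since $d(c,c')\le d(o,c)+d(o,c')$,
\begin{equation}\label{wide}
\mbox{if $ac$ and $a'c'$ are wide and $[caa'c']$, then $a=a'$.}
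\end{equation}
A pair of vertices of $X$ is {\em good\/} if it is wide and neither
vertex lies in a long column when the other is the root.

\begin{lemma}\label{band}
For each line $L$, let $F_L$ be a set of pairwise overlapping good pairs
that generate $L$. Then $\sum_L|F_L|\le\rho^2t\,(4+\log_2t)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{joints} to each nonempty $F_L$, and let $\prec$ be the
order of the joints along $\Pi$. Each pair in $F_L$ has a left and a
right vertex, and all left vertices precede all right vertices. If
joints $x\prec z$ enclose a pair from $F_L$, then $S(x,z)$ and $S(z,x)$
lie in $L$, while $L\subseteq\ov{xz}$ by Lemma~\ref{joints}. Hence
\begin{equation}\label{outer}
\ov{xz}=L\cup I(x,z).
\end{equation}

By (C1), each left vertex is in fewer than $\rho$ pairs of $F_L$. Select
every $\rho$-th left vertex, starting with the first. This gives
$x_1\prec\dots\prec x_N$ with $N=N(L)\ge|F_L|/\rho^2$; choose $y_i$ with
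$x_iy_i\in F_L$. We have $I(x_i,y_{i+1})\not\subseteq L$. Otherwise, by
(\ref{outer}), each left vertex from $x_i$ to $x_{i+1}$ would generate
$L$ with $y_{i+1}$, and by (C1) the pair $x_{i+1}y_{i+1}$ would not be
good. In particular $y_i\prec y_{i+1}$.

Call $(L,i)$ a {\em shift\/} if $2\le i\le N-1$. For a shift, write
$x,y,x_+,y_+$ for $x_i,y_i,x_{i+1},y_{i+1}$. Let $z$ be the first joint
after $y$ with $I(x,z)\not\subseteq L$, and let $s$ be the joint just
before $z$. Thus
\[
x\prec x_+\prec y\preceq s\prec z\preceq y_+ .
\]
The pair $xz$ is wide, and it is open because $x_1\in S(x,z)\sm\{x\}$.
We say that the shift {\em produces\/} the line $\ov{xz}$. It suffices
to show that there are at most $t\log_2t+2t$ shifts.

For a joint $p\succeq y_1$, put $U(p)=S(p,x_1)$. This is the part of $L$
from $p$ onwards. Let $\mathcal L(p)$ be the set of lines
$\Lambda\supseteq U(p)$ such that no vertex of $U(p)\sm\{p\}$ has a
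neighbour in $\Lambda\sm U(p)$. By (\ref{outer}) and Lemma~\ref{cut}(b),
$L\in\mathcal L(p)$. It follows that
$\mathcal L(p)\subseteq\mathcal L(q)$ whenever $p\prec q$. Call a shift
{\em heavy\/} if $|\mathcal L(s)|>|\mathcal L(z)|/2$. Since
$1\le|\mathcal L(p)|\le t$, each line $L$ has at most $\log_2t$ shifts
that are not heavy. We will show that each line $M$ is produced by at
most two heavy shifts.

\medskip
Consider two shifts that produce $M$, and mark the data of the second
with primes. Their pairs $xz$ and $x'z'$ are not apart. Indeed, suppose
that they are, and write the second as $ac$ with inner end $a$. If $z$
is the other inner end, then $[xyzac]$, contrary to (\ref{wide}) for
$xy$ and $ac$. If $x$ is, then $[y_+x_+xac]$ by Lemma~\ref{two}(b),
contrary to (\ref{wide}) for $x_+y_+$ and $ac$.

So the pairs $xz$ of all the shifts that produce $M$ overlap pairwise.
By Lemma~\ref{joints} they lie on one geodesic in $M$, and each is
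directed from $x$ to $z$ in one of two ways. It remains to show that two
distinct shifts with the same direction cannot both be heavy.

We first show $z=z'$. Suppose that $z$ precedes $z'$. By
Lemma~\ref{cut}(b) for the pair $xz$, every geodesic from $x'$ to $z'$
passes through $z$. So $z$ is a joint of $L'$ with
$x'\prec z\preceq s'$. Now $I(x',z')=I(x',z)\cup I(z,z')$ is not
contained in $L'$, whereas $I(x',z)$ is. Hence
$I(z,z')\not\subseteq L'$, which forces $z\prec x'_+$.
Lemma~\ref{cut}(c) gives $[xz'y'_+]$, and so $[xzx'_+y'_+]$ with
$z\ne x'_+$. This contradicts (\ref{wide}).

Thus $z=z'$, and the sets $U(z)=S(z,x)$ and $U'(z)=S(z,x')$ are equal by
Lemma~\ref{cut}(b). Call this set $W$. Then
$\mathcal L(z)=\mathcal L'(z)$ and $U(s)=W\cup I(s,z)$. Moreover,
\[
L=W\cup I(s,z)\cup\bigl(M\cap S(s,z)\bigr).
\]
Here $\subseteq$ follows from Lemma~\ref{joints}. For $\supseteq$, note
that $I(s,z)\subseteq I(x_+,y_+)\subseteq L$, that
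$M\sm L\subseteq I(x,z)$, and that
$I(x,z)\cap S(s,z)\subseteq I(x,s)\subseteq L$. So $s=s'$ would imply
$L=L'$, and the shifts would be equal.

Hence $s\ne s'$, and we may assume $d(s',z)\ge d(s,z)$, so that
$s'\notin U(s)$. Suppose that a line $\Lambda$ belongs to both
$\mathcal L(s)$ and $\mathcal L'(s')$. Every geodesic from $z$ to $s'$
lies in $\Lambda$ and leaves $U(s)$, so it passes through $s$. Then $s$
is a joint of $L'$ strictly between $s'$ and $z$, which is impossible.
So $\mathcal L(s)$ and $\mathcal L'(s')$ are disjoint subsets of
$\mathcal L(z)$, and the two shifts are not both heavy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be a scattered set of $B$ vertices, let $\Delta$ be the largest
degree of a vertex in $X$, and put $\sigma=\min\{\Delta,\sqrt t\}$. We
first show that
\begin{equation}\label{key}
B^2=O\bigl(Bt^{3/4}+t^{3/2}\log 2t+\sigma t^{5/4}\bigr).
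\end{equation}
Every three vertices of $X$ form a triangle with a longest side. So we
can choose $o\in X$ such that at least $\binom B3/B$ two-element subsets
of $X$ are wide. The neighbours of a vertex are at mutual distances $1$
and $2$, and lines in a subspace are traces of lines of $G$. So by (ii),
all degrees are $O(t^{3/4})$. Together with Lemma~\ref{long}, this shows
that all but $O(Bt^{3/4})$ of the wide subsets are good pairs. By
Lemma~\ref{closed}, $O(t^{3/2})$ of these are closed.

Consider the open good pairs that generate a line $L$. If no two are
apart, let $F_L$ consist of all of them. Otherwise, by (\ref{wide}), two
of them are $ac$ and $ac'$ with $[cac']$. Take one vertex from each
component of $G[L]-a$ that contains a vertex forming with $a$ a good
pair that generates $L$, choosing a vertex of this kind each time. By
Lemma~\ref{cut}(b), $a$ lies between every two of them. By
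(\ref{star}), they generate distinct lines in twos, so there are
$O(\sqrt t)$ of them; there are also at most $\Delta$. By (C1), vertex
$a$ is therefore in $O(\sigma\rho)$ good pairs that generate $L$.

Let $F_L$ consist of the open good pairs that generate $L$ and avoid
$a$. Each $xy\in F_L$ has $a\in I^\circ(x,y)$. Otherwise $x$ and $y$ lie
in one component of $G[L]-a$, which we may assume misses $c$; then
$x,y\in S(a,c)$, and Lemma~\ref{two}(a) contradicts (\ref{wide}). So no
two pairs in $F_L$ are apart, and they overlap by Lemma~\ref{two}(c).
Lemma~\ref{band} now shows that there are
$O(\sigma\rho t+\rho^2t\log2t)$ open good pairs in all. This proves
(\ref{key}).

\medskip
Now let $G$ be bridgeless, so that it has no vertex of degree one. If at
least $n/2$ vertices have degree at least three, let $X$ be the set of
these vertices. It is scattered, and (\ref{key}) with
$\sigma\le\sqrt t$ gives $t=\Omega(n^{8/7})$.

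Otherwise at least $n/2$ vertices have degree two. Let $X$ consist of
one vertex from each ear. This set is scattered and $\sigma\le2$, so
(\ref{key}) gives $B=O(t^{3/4}\sqrt{\log2t})$. By the Cauchy--Schwarz
inequality and Lemma~\ref{ears},
\[
n^2/4\le\Bigl(\sum k_i\Bigr)^2\le B\sum k_i^2=O\bigl(B(t+B)\bigr)
=O\bigl(t^{7/4}\sqrt{\log2t}\,\bigr).
\]
As $t\le n^2$, the theorem follows.
\end{proof}

\section{Related theorems}

We now show that the exponent in Theorem~\ref{main} cannot be raised.

\begin{proof}[Proof of Theorem~\ref{upper}]
Complete graphs deal with small $n$. For $s\ge2$, define a graph $H_s$
as follows. Take three paths, called {\em strands\/} and numbered modulo
$3$, that start at a common vertex $o$ and are otherwise disjoint. For
$j=1,\dots,s^2$, add an edge, called a {\em tie}, between the vertices
at distance $js$ from $o$ on strands $j$ and $j+1$. Each strand stops at
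its last tie. The graph $H_s$ has $3s^3-s$ vertices besides $o$.

Given a large $n$, let $s=\lfloor n^{1/7}\rfloor$. Take
$\lfloor(n-3)/(3s^3-s)\rfloor=O(s^4)$ copies of $H_s$ and identify their
vertices $o$. Let the remaining vertices, of which there are at least
two and at most $O(s^3)$, form a clique together with $o$. Call the
copies and the clique {\em blocks}, and regard each edge of the clique
at $o$ as a strand. There are $O(s^4)$ strands. Write $h(p)=d(o,p)$.

Two vertices that share no block generate the union of their two
strands. For two vertices of one block, the line contains all vertices
outside the block if they share a strand, and none of these otherwise.

\medskip
{\em No line is universal.} It remains to consider two vertices on one
strand. A vertex equidistant from the ends of an edge between them is
not on their line, so it suffices to find such a vertex for each edge of
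a strand. In the clique this is clear. In $H_s$, by (\ref{cycle}), it
suffices that a shortest cycle through the edge be odd.

A cycle of length less than $6s$ lies between heights $(j-1)s$ and
$(j+1)s$ for some $j$. For $2\le j<s^2$ there is exactly one cycle in
this range, and it has length $4s+3$. For $j=1$ there are three, of
lengths $2s+1$, $4s+1$ and $4s+2$, and each edge of the last lies on one
of the first two. Every edge of a strand lies on one of the cycles
listed. So a shortest cycle through it is odd.

\medskip
{\em There are $O(s^8)$ lines.} Vertices that share no block generate
$O(s^8)$ lines, and vertices of the clique generate $O(s^6)$. We will
show that the vertices of one copy of $H_s$ generate $O(s^4)$ lines.
There are $O(s^4)$ choices of $x,y$ in the copy with
$|h(x)-h(y)|<10s$, so assume $h(y)\ge h(x)+10s$.

For $p,q$ in the copy, put $\delta(p,q)=d(p,q)-|h(p)-h(q)|$. Then
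$\delta(p,q)=0$ if and only if $p,q$ share a strand. Otherwise
$\delta(p,q)=1$ if and only if a tie joins their strands at a height
between $h(p)$ and $h(q)$, inclusive. Any three consecutive ties join
all three pairs of strands. So $\delta(p,q)\ge2$ implies
$|h(p)-h(q)|<3s$, and then $d(p,q)<10s$, by descending to a suitable tie
or to $o$.

Let $a,b,c$ be an ordering of $p,x,y$. If $[abc]$, then
$d(a,c)\ge10s$, so $\delta(a,c)\le1$. The quantity
\[
|h(a)-h(b)|+|h(b)-h(c)|-|h(a)-h(c)|
\]
is even and nonnegative. It follows that $[abc]$ holds if and only if
$h(b)$ lies weakly between $h(a)$ and $h(c)$ and
\[
\delta(a,b)+\delta(b,c)=\delta(a,c)\le1.
\]

Partition the copy into $O(s^2)$ {\em cells\/}: the single vertices
whose height is a multiple of $s$, and the segments of strands strictly
between consecutive multiples. Move $x$ within its cell, keeping
$h(y)\ge h(x)+10s$. No value $\min\{\delta(x,q),2\}$ changes. The order
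of $h(x)$ and $h(p)$ can change only if both lie strictly between the
same two consecutive multiples of $s$. Such a vertex $p$ is always on
$\ov{xy}$ if it is in the cell of $x$, and never otherwise, since then
$\delta(p,x)\ge2$. So $\ov{xy}$ does not change. The same applies to
$y$. Thus $\ov{xy}$ depends only on the cells of $x$ and $y$, which
leaves $O(s^4)$ possibilities.
\end{proof}

The proof of (\ref{key}) makes no assumption about bridges or universal
lines. The vertices of degree other than two form a scattered set, and
so
\begin{itemize}
\item every connected graph with $B\ge2$ vertices of degree other than
two has $\Omega(B^{8/7})$ lines.
\end{itemize}

Theorem~\ref{main} allows universal lines, and so it also bears on the
study, begun in \cite{AMRZ}, of bridgeless graphs with fewer lines than
vertices:
\begin{itemize}
\item only finitely many connected bridgeless graphs have fewer lines
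than vertices.
\end{itemize}
In particular, Zwols's conjecture that every connected graph with no
induced $C_4$ has a bridge or at least as many lines as vertices (see
\cite{C18}) holds for all sufficiently large graphs.

The factor $(\log n)^{2/7}$ between Theorems~\ref{main} and~\ref{upper}
comes from Lemma~\ref{band} alone. We do not know whether it can be
removed.

\begin{thebibliography}{99}

\bibitem{ABMZ} P. Aboulker, L. Beaudou, M. Matamala and J. Zamora,
Graphs with no induced house nor induced hole have the de
Bruijn--Erd\H os property, {\em Journal of Graph Theory\/} {\bf 100}
(2022), 638--652.

\bibitem{ACHKS} P. Aboulker, X. Chen, G. Huzhang, R. Kapadia and
C. Supko, Lines, betweenness and metric spaces, {\em Discrete \&
Computational Geometry\/} {\bf 56} (2016), 427--448.

\bibitem{AK} P. Aboulker and R. Kapadia, The Chen--Chv\'atal conjecture
for metric spaces induced by distance-hereditary graphs,
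arXiv:1312.3214.

\bibitem{AMRZ} P. Aboulker, M. Matamala, P. Rochet and J. Zamora, A new
class of graphs that satisfies the Chen--Chv\'atal conjecture,
arXiv:1606.06011.

\bibitem{chordal} L. Beaudou, A. Bondy, X. Chen, E. Chiniforooshan,
M. Chudnovsky, V. Chv\'atal, N. Fraiman and Y. Zwols, A De
Bruijn--Erd\H os theorem for chordal graphs, arXiv:1201.6376.

\bibitem{CC08} X. Chen and V. Chv\'atal, Problems related to a de
Bruijn--Erd\H os theorem, {\em Discrete Applied Mathematics\/}
{\bf 156} (2008), 2101--2108.

\bibitem{CC11} E. Chiniforooshan and V. Chv\'atal, A de
Bruijn--Erd\H os theorem and metric spaces, {\em Discrete Mathematics \&
Theoretical Computer Science\/} {\bf 13} (2011), 67--74.

\bibitem{C14} V. Chv\'atal, A de Bruijn--Erd\H os theorem for 1-2 metric
spaces, {\em Czechoslovak Mathematical Journal\/} {\bf 64} (2014),
45--51.

\bibitem{C18} V. Chv\'atal, A De Bruijn--Erd\H os theorem in graphs?,
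arXiv:1812.06288.

\bibitem{DE48} N.G. De Bruijn and P. Erd\H os, On a combinatorial
problem, {\em Indagationes Mathematicae\/} {\bf 10} (1948), 421--423.

\bibitem{E43} P. Erd\H os, Three point collinearity, {\em American
Mathematical Monthly\/} {\bf 50} (1943), Problem 4065, p.~65.

\bibitem{H} C. Huang, Improved lower bound towards Chen--Chv\'atal
conjecture, arXiv:2310.15058.

\bibitem{MPZ} M. Matamala, J.P. Pe\~na and J. Zamora, Locally connected
graphs: metric properties, arXiv:2502.20628.

\bibitem{MV} M. Matamala and L. Villarroel-Sep\'ulveda, Chen--Chv\'atal
conjecture for graphs of diameter 3, arXiv:2512.12047.

\bibitem{ST} D.D. Sleator and R.E. Tarjan, A data structure for dynamic
trees, {\em Journal of Computer and System Sciences\/} {\bf 26} (1983),
362--391.

\end{thebibliography}
\end{document}
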